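\documentclass[reqno,10pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\gS}{g_{\mathbb S}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\Per}{{\rm Per}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Sec}{{\rm Sec}}
\newcommand{\AVR}{{\rm AVR}}
\newcommand{\inj}{{\rm inj}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Ex}{\mathcal E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Non-existence of isoperimetric sets under positive Ricci curvature\\ and Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a complete Riemannian manifold with non-negative Ricci curvature and Euclidean volume growth, isoperimetric sets are
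known to be open and bounded. Under various additional hypotheses they are also known to exist for all large volumes.
We show that in general they need not exist at all. For every \(n\geq3\) and \(\theta\in(0,1)\), we construct a complete
metric on \(\R^n\) with positive Ricci curvature, bounded sectional curvature and asymptotic volume ratio \(\theta\) that has
no isoperimetric set of any volume. We then determine all the possibilities: a subset of \((0,\infty)\) is the set of
volumes of the isoperimetric sets of such a metric if and only if it is a countable union of compact sets. The main tool is
a way of joining two manifolds with positive Ricci curvature and conical ends at an arbitrarily small cost in asymptotic
volume ratio.
\end{abstract}

\section{Introduction}
\subsection{General overview}
The isoperimetric problem on non-compact spaces with a lower Ricci bound has two sides, regularity and existence.
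Topological regularity is by now well understood. Isoperimetric sets have open representatives, which are bounded as soon as
the volumes of unit balls are bounded from below. This was proved for \({\sf RCD}(K,N)\) spaces in \cite{APP} and for PI spaces
with a deformation property in \cite{APPV}. Pasqualetto and Rajala \cite{PR} derived the deformation property from Laplacian
comparison, and so reached all essentially non-branching \({\sf MCP}(K,N)\) spaces. Much of the motivation for these results
comes from the existence problem, where a minimising sequence may escape to infinity and has to be studied in a non-smooth
limit space \cite{AFP,ANP,APPS1,APPS2}; see the survey \cite{Poz}.
\medskip

The basic setting for the existence problem is that of complete manifolds with \(\Ric\geq0\). If unit balls collapse, then the
isoperimetric profile vanishes identically and there is nothing to minimise. The strongest natural non-collapsing hypothesis
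is \emph{Euclidean volume growth}, under which a sharp isoperimetric inequality holds \cite{AFM,BK,Bre23}. Isoperimetric sets
exist for all volumes on surfaces of non-negative curvature \cite{Rit}, and on manifolds with \(\Ric\geq0\) that are flat at
infinity \cite{MN,AFP}. Assuming \(\Ric\geq0\) and Euclidean volume growth, Antonelli, Bru\`e, Fogagnolo and Pozzetta \cite{ABFP}
proved existence for all \emph{large} volumes in two cases: when no asymptotic cone splits off a line, and when the sectional
curvature is non-negative. See \cite{APPS2} for non-smooth versions. In the opposite direction, Antonelli and Glaudo \cite{AG}
found manifolds of positive sectional curvature and Euclidean volume growth without isoperimetric sets of \emph{small} volume.
These works leave open whether \(\Ric\geq0\) and Euclidean volume growth alone give isoperimetric sets for all large volumes,
or even for one volume. This paper has two aims:
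\begin{itemize}
\item To answer both questions in the negative, in every dimension \(n\geq3\) and with bounded geometry.
\item To characterise the sets of volumes for which isoperimetric sets can exist.
\end{itemize}

\subsection{Statement of results}
Let \(M\) be a complete non-compact Riemannian manifold of dimension \(n\). We write \(|E|\) and \(\Per(E)\) for the volume and
the perimeter of \(E\subseteq M\), and
\[
I_M(v)\coloneqq\inf\big\{\Per(E)\;\big|\;E\subseteq M,\ |E|=v\big\}\quad\text{ for }v>0
\]
for the \emph{isoperimetric profile}. A set that attains the infimum is an \emph{isoperimetric set}. We put
\[
\Ex(M)\coloneqq\big\{v>0\;\big|\;M\text{ contains an isoperimetric set of volume }v\big\}.
\]
When \(\Ric\geq0\), the \emph{asymptotic volume ratio} is \(\AVR(M)\coloneqq\lim_{r\to\infty}|B(x,r)|/(\omega_nr^n)\in[0,1]\),
where \(\omega_n\) is the volume of the Euclidean unit ball. Euclidean volume growth means that \(\AVR(M)>0\).

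\begin{theorem}\label{thm:none}
Let \(n\geq3\) and \(\theta\in(0,1)\). There is a complete smooth metric on \(\R^n\) with \(\Ric>0\), \(|\Sec|\leq1\) and
\(\AVR=\theta\) that has no isoperimetric set of any volume.
\end{theorem}

The results recalled above show that the statement is close to optimal. It fails for \(n=2\), and for \(\theta=1\) the manifold
would be flat. One cannot replace \(\Ric>0\) by \(\Sec\geq0\), nor require the curvature to tend to zero at infinity.
\medskip

The construction rests on a gluing theorem. We call \(N=(\R^n,g)\) a \emph{cone-ended manifold of slope \(a\in(0,1)\)} if \(g\)
is smooth and complete, \(\Ric>0\), and outside a Euclidean ball we have, in polar coordinates with a suitably reparametrised radius,
\[
g=\d r^2+h(r)^2\gS,\qquad\frac{h(Lr)}{L}\to ar\ \text{ in }C^\infty_{loc}(0,\infty)\text{ as }L\to\infty.
\]
Here \(\gS\) is the unit round metric on \(\Sph\). Such a manifold has \(\AVR(N)=a^{n-1}\). For large \(t\) we denote by \(N(t)\)
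the open disc obtained from \(N\) by removing \(\{r\geq t\}\).

\begin{theorem}\label{thm:glue}
Let \(n\geq3\), let \(N_1,N_2\) be cone-ended manifolds of slopes \(a_1,a_2\), and let \(0<b<\min\{a_1,a_2\}\). There are
constants \(c,C>0\) such that, for every sufficiently large \(L\), there is a cone-ended manifold \(M_L\) of slope \(b\) with
the following properties:
\begin{itemize}
\item[\(\rm i)\)] \(M_L\) contains disjoint open sets isometric to \(N_1(3cL)\) and \(N_2(3cL)\).
\item[\(\rm ii)\)] At every point outside the copies of \(N_1(cL)\) and \(N_2(cL)\), we have \(|\Sec|\leq C/L^2\) and \(\inj\geq L/C\).
\end{itemize}
\end{theorem}

By the Bishop--Gromov inequality, \(b\) cannot exceed \(\min\{a_1,a_2\}\). The point of Theorem \ref{thm:glue} is that it can be
arbitrarily close to this bound. Informally, the product of a line and a cone has a whole line of vertices, all with the same
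density. A small convex perturbation of this product has just two vertices, and their densities are almost equal to the density
at infinity. The cross-sections at the two vertices and at infinity are far from round. Under a Ricci bound, however, they can
be made round over a long range of scales with almost no loss of volume. One then inserts \(N_1\) and \(N_2\) at the two vertices.
The details are in Section \ref{s:glue}.

Several ingredients come from earlier work. Inserting small pieces along an almost singular edge by means of necks is an idea of
Perelman \cite{Per}, which Menguy \cite{Men} used to build examples with Euclidean volume growth and infinite topology. Our neck is
a variant of the slowly varying cones of Colding and Naber \cite{CN}. Convex hypersurfaces that become more favourable at infinity
are the source of non-existence in \cite{AG}. What we add is the sharp control of the volume ratio, and an exact control of the
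isoperimetric profile through infinitely many gluings.
\medskip

Applying Theorem \ref{thm:glue} repeatedly, we obtain a complete description of the sets \(\Ex(M)\).

\begin{theorem}\label{thm:all}
Let \(n\geq3\), \(\theta\in(0,1)\) and \(S\subseteq(0,\infty)\). The following are equivalent:
\begin{itemize}
\item[\(\rm i)\)] \(S\) is a countable union of compact sets, possibly empty.
\item[\(\rm ii)\)] \(S=\Ex(M)\) for a complete manifold \(M=(\R^n,g)\) with \(\Ric>0\), \(|\Sec|\leq1\) and \(\AVR(M)=\theta\).
\item[\(\rm iii)\)] \(S=\Ex(M)\) for a complete non-compact \(n\)-manifold \(M\) with Ricci curvature bounded from below and
\(\inf_{x\in M}|B(x,1)|>0\).
\end{itemize}
Moreover, in \(\rm ii)\) the profile \(I_M\) can be taken to be the smooth function \(I_*\) in \eqref{eq:model}, which depends
only on \(n\) and \(\theta\).
\end{theorem}

For example, isoperimetric sets may exist for exactly one volume, or exactly for the rational volumes. By Baire's theorem they
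cannot exist exactly for the irrational ones. The equivalence of ii) and iii) says that positive Ricci curvature, Euclidean volume
growth and bounded curvature together put no restriction on \(\Ex(M)\) beyond the one that follows from the boundedness theorem in
\cite{PR}. The last sentence says that \(\Ex(M)\) cannot be read from the profile.

Theorem \ref{thm:none} is the case \(S=\varnothing\). We prove Theorem \ref{thm:all} in Section \ref{s:all}, by gluing rotationally
symmetric manifolds whose profiles lie above \(I_*\), touch it on prescribed compact sets, and converge to it.

\section{Preliminaries}
From now on \(n\geq3\). We set \(\beta\coloneqq(n-1)/n\) and \(c_n\coloneqq n\omega_n^{1/n}\), so that the Euclidean profile is
\(c_nv^\beta\). Sets of finite perimeter are identified when they differ by a null set.

\subsection{Isoperimetric sets under non-negative Ricci curvature}
We use the following known results.

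\begin{theorem}\label{thm:known}
Let \(M\) be a complete \(n\)-manifold with \(\Ric\geq0\) and \(\AVR(M)\geq\theta>0\). Then:
\begin{itemize}
\item[\(\rm i)\)] {\rm\cite{Bre23,BK}} \(I_M(v)\geq c_n\theta^{1/n}v^\beta\) for every \(v>0\).
\item[\(\rm ii)\)] {\rm\cite{APPS1}} The function \(I_M^{1/\beta}\) is concave. In particular, \(I_M(tv)\geq t^\beta I_M(v)\)
for \(t\in(0,1]\).
\item[\(\rm iii)\)] {\rm\cite{MN}} If \((M,x_j)\) converges smoothly to Euclidean space for every diverging sequence \((x_j)_j\),
then \(\Ex(M)=(0,\infty)\).
\end{itemize}
\end{theorem}

Item iii) applies to every cone-ended manifold. The next estimate is also known \cite{APPS1}, and we include its short proof.

\begin{lemma}\label{lem:diam}
There is \(D=D(n,\theta)\) such that, if \(M\) is as in Theorem \ref{thm:known}, then every isoperimetric set \(E\subseteq M\)
of volume \(v\) is compactly contained in a ball of radius \(Dv^{1/n}\).
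\end{lemma}
\begin{proof}
Let \(x\) be a density point of \(E\) and put \(u(r)\coloneqq|E\cap B(x,r)|/v\). This function is locally Lipschitz, and positive
for \(r>0\). By the coarea formula, for a.e.\ \(r>0\) we have
\[
\Per(E\cap B(x,r))+\Per(E\setminus B(x,r))\leq\Per(E)+2vu'(r).
\]
Theorem \ref{thm:known} i), ii) then gives
\[
2vu'\geq I_M(v)\big(u^\beta+(1-u)^\beta-1\big)\geq c_n\theta^{1/n}v^\beta\big(u^\beta+(1-u)^\beta-1\big).
\]
The function \((t^\beta+(1-t)^\beta-1)^{-1}\) is positive and integrable on \((0,1)\). Hence \(u\) reaches the value \(1\) at a
radius that is at most a constant, depending on \(n\) and \(\theta\), times \(v^{1/n}\).
\end{proof}

Suppose that \(|\Sec|\leq\kappa\) on \(B(x,\rho)\), that \(\inj(x)>\rho\) and that \(\kappa\rho^2\leq1\). By Rauch's theorem,
normal coordinates on \(B(x,\rho)\) are bi-Lipschitz with constant \(1+O(\kappa\rho^2)\). So there is \(C_n>0\) such that
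\begin{equation}\label{eq:flat}
\Per(E)\geq(1-C_n\kappa\rho^2)\,c_n|E|^\beta\quad\text{ for every }E\Subset B(x,\rho).
\end{equation}

\subsection{Rotationally symmetric metrics}
The radial and tangential sectional curvatures of \(\d r^2+h(r)^2\gS\) are \(-h''/h\) and \((1-h'^2)/h^2\). Thus \(\Ric>0\) forces
\(h''<0\). Conversely, \(h''<0\) and \(0<h'<1\) imply \(\Ric>0\).

We need Brendle's version of Alexandrov's theorem.

\begin{theorem}[{\cite[Theorem 1.4]{Bre13}}]\label{thm:brendle}
Let \(\d r^2+h(r)^2\gS\) be a smooth metric on \(\R^n\) with \(h(0)=0\). Assume that, for \(r>0\),
\[
h'>0,\qquad2\frac{h''}{h}-(n-2)\frac{1-h'^2}{h^2}\ \text{ is non-decreasing},\qquad\frac{h''}{h}+\frac{1-h'^2}{h^2}\neq0.
\]
Then every closed connected embedded hypersurface of constant mean curvature is a sphere centred at the origin.
\end{theorem}

It is convenient to use \(\rho=h(r)\) as the radial variable. Given a function \(m\colon[0,\infty)\to[0,1)\), we set
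\[
g_m\coloneqq\frac{\d\rho^2}{1-m(\rho)}+\rho^2\gS,\qquad V_m(\rho)\coloneqq n\omega_n\int_0^\rho\frac{s^{n-1}}{\sqrt{1-m(s)}}\,\d s.
\]
The centred sphere of parameter \(\rho\) has area \(n\omega_n\rho^{n-1}\) and encloses the volume \(V_m(\rho)\).

\begin{proposition}\label{prop:radial}
Let \(m(\rho)=\rho^2K(\rho)\), where \(K\) is smooth, even and positive. Assume that \(m(L\rho)\to1-a^2\) in
\(C^\infty_{loc}(0,\infty)\) as \(L\to\infty\), for some \(a\in(0,1)\), and that
\begin{equation}\label{eq:cond}
m'>0,\qquad2m-\rho m'>0,\qquad2(n-2)m-(n-3)\rho m'-\rho^2m''>0\quad\text{ for }\rho>0.
\end{equation}
Then \(N\coloneqq(\R^n,g_m)\) is a cone-ended manifold of slope \(a\) with \(0<\Sec\leq K(0)\), and
\begin{equation}\label{eq:profile}
I_N(V_m(\rho))=n\omega_n\rho^{n-1}\quad\text{ for every }\rho>0.
\end{equation}
\end{proposition}
\begin{proof}
In Cartesian coordinates \(g_m=|\d x|^2+\frac{K}{1-m}(x\cdot\d x)^2\), so the metric is smooth. In terms of arclength we have
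\(h'=\sqrt{1-m(h)}\), which gives the required asymptotics. The tangential curvature is \(K\) and the radial one is
\(m'/(2\rho)=K+\rho K'/2\). The last two inequalities in \eqref{eq:cond} read
\[
-\rho^3K'>0,\qquad-\rho^3(nK+\rho K')'>0.
\]
Hence \(0<\Sec\leq K(0)\). The second and third expressions in Theorem \ref{thm:brendle} are \(-(nK+\rho K')\) and \(-\rho K'/2\),
so that theorem applies.

Fix \(v>0\). By Theorem \ref{thm:known} iii) and Lemma \ref{lem:diam}, there is a bounded isoperimetric set \(E\) of volume \(v\).
Spherical symmetrisation preserves the volume and does not increase the perimeter \cite{MHH}. So we may assume that \(E\) is invariant
under the group \(O(n-1)\) that fixes an axis.

The boundary of \(E\) is smooth and has constant mean curvature outside a closed set of dimension at most \(n-8\). Its tangent cones
are area-minimising, and a point with a flat tangent cone is regular \cite{Mor}. Orbits off the axis have dimension \(n-2\), so singular
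points can only lie on the axis. At a point of the axis, a tangent cone is \(O(n-1)\)-invariant. Its cross-section is therefore a union
of parallels of \(\Sph\) that are minimal, so it is the equator. Thus \(\partial E\) is smooth.

By Theorem \ref{thm:brendle}, each component of \(\partial E\) is a centred sphere. The outermost one encloses a volume of at least
\(v\), so \(\Per(E)\) is at least the perimeter of the centred ball of volume \(v\). This proves \eqref{eq:profile}.
\end{proof}

\subsection{Convex cones and regularised maxima}
For a metric \(k\) on \(\Sph\), we denote by \({\rm C}(k)\) the cone \(\d r^2+r^2k\). For a convex, positively \(1\)-homogeneous function
\(F\colon\R^n\to\R\), the \textbf{density} of its graph at the vertex is
\begin{equation}\label{eq:density}
\Theta(F)\coloneqq\frac1{\omega_n}\int_{\{|x|^2+F^2<1\}}\sqrt{1+|\nabla F|^2}\,\d x.
\end{equation}
If \(F\) is smooth away from the origin, then its graph is isometric to \({\rm C}(k_F)\). Here \(k_F\) is the metric of the intersection
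of the graph with the unit sphere of \(\R^{n+1}\), which we parametrise radially by \(\Sph\). The volume of \(k_F\) is \(n\omega_n\Theta(F)\).

We say that \(F\) is \textbf{admissible} if \(F=\ell+F_0\), where \(\ell\) is linear and \(F_0\) is a norm that is smooth, with Hessian of
rank \(n-1\), away from the origin.

\begin{lemma}\label{lem:links}
Let \(F=\ell+F_0\) be admissible. The metrics \(k_{\ell+sF_0}\), \(s\in[0,1]\), form a smooth path, and:
\begin{itemize}
\item[\(\rm i)\)] \(k_\ell\) is isometric to \(\gS\), and \(k_{\ell+sF_0}\) has \(\Sec>1\) for \(s>0\).
\item[\(\rm ii)\)] The function \(s\mapsto\Theta(\ell+sF_0)\) is non-increasing.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf i).} The graph of \(\ell\) is a hyperplane. For \(s>0\), the cross-section is a hypersurface of \(\mathbb S^n\) with definite second
fundamental form, and the claim follows from the Gauss equation.\\
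{\bf ii).} By Crofton's formula and convexity, \(\Theta(\ell+sF_0)\) is the probability that a random great circle of \(\mathbb S^n\) meets
the interior of the epigraph of \(\ell+sF_0\). These epigraphs decrease with \(s\).
\end{proof}

Fix an even smooth probability density \(\vartheta\) supported in \([-1/2,1/2]\). For \(\kappa>0\), the \textbf{regularised maximum}
(see \cite[Chapter I, \S5]{Dem}) is
\[
{\rm max}_\kappa(t_1,\ldots,t_p)\coloneqq\int_{\R^p}\max_i(t_i+\kappa s_i)\,\vartheta(s_1)\cdots\vartheta(s_p)\,\d s.
\]
It is smooth and convex, and its partial derivatives are non-negative with sum \(1\). It does not depend on \(t_i\) where
\(t_i<\max_{j\neq i}t_j-\kappa\), and it equals \(t_i\) where \(t_i>\max_{j\neq i}t_j+\kappa\). We set
\({\rm min}_\kappa(t_1,t_2)\coloneqq-{\rm max}_\kappa(-t_1,-t_2)\).

\section{Proof of Theorem \ref{thm:glue}}\label{s:glue}
We first construct a neck that changes the cross-section of a cone; compare with \cite{CN}.

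\begin{lemma}\label{lem:neck}
Let \((k_s)_{s\in[0,1]}\) be a smooth path of metrics on \(\Sph\), all of the same total volume, with \(\Ric(k_s)>(n-2)k_s\).
Let \(\Lambda>1\) satisfy \(\Ric(k_0)\geq(n-2)\Lambda^2k_0\). Then \((0,\infty)\times\Sph\) carries a metric with \(\Ric\geq0\), and
\(\Ric>0\) somewhere, that coincides with \({\rm C}(\Lambda^2k_0)\) near \(0\) and is isometric to an end of \({\rm C}(k_1)\) near infinity.
\end{lemma}
\begin{proof}
By Moser's theorem \cite{Mos}, after pulling back by an isotopy that starts at the identity we may assume that all the \(k_s\) have the
same volume form. Choose \(\delta>0\) such that
\[
1+\delta<\Lambda,\qquad\Ric(k_s)\geq(n-2)(1+2\delta)^2k_s\quad\text{ for every }s\in[0,1].
\]
Let \(T>1\) be large. Take a smooth concave function \(\varphi\colon[0,\infty)\to[0,\infty)\) with \(\varphi(0)=0\), with \(\varphi'=\Lambda\)
near \(0\), with \(\varphi'=1\) near infinity, and with
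\[
\varphi'(r)=1+\delta-\frac{\delta}{2T}\log r\quad\text{ for }r\in[1,e^T].
\]
Then \(r\leq\varphi(r)\leq\Lambda r\). Fix a smooth \(\chi\colon\R\to[0,1]\), equal to \(0\) on \((-\infty,0]\) and to \(1\) on \([1,\infty)\).
Put \(s(r)\coloneqq\chi(T^{-1}\log r)\) and
\[
g\coloneqq\d r^2+g_r,\qquad g_r\coloneqq\varphi(r)^2k_{s(r)}.
\]
This metric has the required form near \(0\) and near infinity.

The shape operator of the slices is \(A=(\varphi'/\varphi){\rm Id}+B\), where \(B=\frac12s'\,k_s^{-1}\partial_sk_s\). Since the volume form
of \(k_s\) is constant, \(\tr B=0\). For a \(g\)-unit vector \(X\) tangent to a slice, the Riccati, Codazzi and Gauss equations give
\[\begin{split}
\Ric(\partial_r,\partial_r)&=-(n-1)\frac{\varphi''}{\varphi}-\tr(B^2),\\
\Ric(\partial_r,X)&=({\rm div}_{g_r}B)(X),\\
\Ric(X,X)&=\Ric_{g_r}(X,X)-(n-2)\frac{\varphi'^2}{\varphi^2}-\frac{\varphi''}{\varphi}
-g\Big(\Big(\partial_rB+(n-1)\frac{\varphi'}{\varphi}B\Big)X,X\Big).
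\end{split}\]
For \(r\leq1\) we have \(B=0\), \(s=0\) and \(\varphi'\leq\Lambda\). For \(r\geq e^T\) we have \(B=0\), \(s=1\) and \(\varphi'\leq1+\delta\).
In both ranges \(\Ric\geq0\).

Now let \(r\in[1,e^T]\). Below, \(c,C>0\) are independent of \(T\). We have \(\varphi'\leq1+\delta\) and \(\varphi''=-\delta/(2Tr)\), as well
as \(|s'|\leq C/(Tr)\) and \(|s''|\leq C/(Tr^2)\). Therefore
\[
r^2\Ric(\partial_r,\partial_r)\geq\frac cT-\frac C{T^2},\qquad r^2|\Ric(\partial_r,X)|\leq\frac CT,\qquad r^2\Ric(X,X)\geq c-\frac CT.
\]
The product of the two diagonal bounds has order \(1/T\), while the square of the mixed bound has order \(1/T^2\). So \(\Ric>0\) on this
range when \(T\) is large.
\end{proof}

Next we build a convex hypersurface with two vertices, whose densities are close to its density at infinity. We write points of \(\R^n\)
as \(x=(t,y)\in\R\times\R^{n-1}\), and we set \(e\coloneqq(1,0)\).

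\begin{lemma}\label{lem:convex}
Let \(0<\theta'<\theta''<1\). There are admissible functions \(F_+,F_-,F_\infty\), with densities in \((\theta',\theta'')\), and a convex
function \(\Phi\colon\R^n\to\R\) such that:
\begin{itemize}
\item[\(\rm i)\)] \(\Phi\) is smooth on \(\R^n\setminus\{e,-e\}\).
\item[\(\rm ii)\)] \(\Phi(x)-F_\pm(x\mp e)\) is constant near \(\pm e\).
\item[\(\rm iii)\)] \(\Phi-F_\infty\) is constant outside a ball.
\end{itemize}
\end{lemma}
\begin{proof}
The function \(x\mapsto\alpha|y|\) has density \((1+\alpha^2)^{-(n-2)/2}\). As \(n\geq3\), we can fix \(\alpha>0\) for which this number lies
in \((\theta',\theta'')\). For \(\sigma>0\), define
\[
F(x)\coloneqq\sqrt{\alpha^2|y|^2+\sigma^2t^2},\qquad F_\pm(x)\coloneqq F(x)\pm2\sigma t,\qquad F_\infty(x)\coloneqq F(x)+4\sigma|x|.
\]
These functions are admissible. As \(\sigma\to0\) they converge to \(\alpha|y|\), and their gradients stay bounded and converge almost everywhere.
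By \eqref{eq:density} and dominated convergence, we can fix \(\sigma\) so small that the three densities lie in \((\theta',\theta'')\). Set
\[
\Phi_\pm(x)\coloneqq F(x\mp e)\pm2\sigma t,\qquad\Phi_\infty\coloneqq F_\infty-10\sigma,\qquad
\Phi\coloneqq{\rm max}_\sigma(\Phi_+,\Phi_-,\Phi_\infty).
\]
The function \(\Phi\) is convex. At \(\pm e\) we have \(\Phi_\pm=2\sigma\), \(\Phi_\mp=0\) and \(\Phi_\infty=-5\sigma\). Hence \(\Phi=\Phi_\pm\)
near \(\pm e\), which gives ii). At the origin \(\Phi_\pm=\sigma\) and \(\Phi_\infty=-10\sigma\), so near the origin \(\Phi\) does not depend on
\(\Phi_\infty\). This gives i). Finally, \(F\) is a norm with \(F(e)=\sigma\), so
\[
\Phi_\infty(x)-\Phi_\pm(x)\geq2\sigma|x|-11\sigma\geq3\sigma\quad\text{ for }|x|\geq7.
\]
This gives iii).
\end{proof}

The two lemmas combine into the piece that will join \(N_1\) and \(N_2\).

\begin{proposition}\label{prop:pants}
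Let \(0<b<a<1\). On a closed Euclidean ball with two smaller open balls removed, there is a metric with \(\Ric>0\) and the following property.
In polar coordinates on a collar of each boundary sphere, it has the form \(\d r^2+\varphi(r)^2\gS\), with \(r\) increasing away from the centre
of that sphere, and
\[
0<\varphi'<a\ \text{ on the two inner collars},\qquad b<\varphi'<1\ \text{ on the outer collar}.
\]
\end{proposition}
\begin{proof}
Fix \(b<b'<a'<a\) and apply Lemma \ref{lem:convex} with \(\theta'=(b')^{n-1}\) and \(\theta''=(a')^{n-1}\). The graph of \(\Phi\) has \(\Sec\geq0\)
away from its two vertices. It is isometric to \({\rm C}(k_{F_\pm})\) near the vertices and to \({\rm C}(k_{F_\infty})\) near infinity.
\medskip

\noindent{\bf Step 1: the vertices.} Write \(F_+=\ell+F_0\). Let \(k_s\) be the multiple of \(k_{\ell+sF_0}\) that has the same volume as
\(k_{F_+}\). By Lemma \ref{lem:links} ii) the scaling factor is at most \(1\), and it is less than \(1\) for \(s=0\). So \(k_s\) has \(\Sec>1\)
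for every \(s\in[0,1]\), by Lemma \ref{lem:links} i). Moreover \(k_1=k_{F_+}\), and \(k_0\) is round of radius \(\Theta(F_+)^{1/(n-1)}<a'\).
We can thus apply Lemma \ref{lem:neck} with \(\Lambda\coloneqq a'\,\Theta(F_+)^{-1/(n-1)}\).

The resulting neck starts as \({\rm C}((a')^2\gS)\) and ends as \({\rm C}(k_{F_+})\). After scaling it down, an annulus in its end is isometric
to an annulus in the conical neighbourhood of the vertex over \(e\). We replace the region inside the latter annulus with the region inside the
former. We do the same at the vertex over \(-e\).
\medskip

\noindent{\bf Step 2: the end.} Write \(F_\infty=\ell+F_0\). Let \(k_s\) be the multiple of \(k_{\ell+(1-s)F_0}\) that has the same volume as
\((b')^2\gS\). Since \(\Theta(F_\infty)>(b')^{n-1}\), Lemma \ref{lem:links} shows that all the scaling factors are less than \(1\) and that \(k_s\)
has \(\Sec>1\). Moreover \(k_{F_\infty}=\Lambda^2k_0\) for some \(\Lambda>1\), and \(k_1\) is round of radius \(b'\). Lemma \ref{lem:neck} gives a
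neck that starts as \({\rm C}(k_{F_\infty})\) and ends as \({\rm C}((b')^2\gS)\). After scaling it up, we use it to replace the end of the graph.

Now cut along a round sphere in each of the three round conical regions. We obtain a compact manifold \((P,g)\) with \(\Ric\geq0\) everywhere
and \(\Ric>0\) on a non-empty open set. Its collars have the required form, with \(\varphi'=a'\) on the inner ones and \(\varphi'=b'\) on the outer
one. Every identification of spheres made above is isotopic to an orthogonal map. Hence \(P\), with the coordinates on its collars, is a ball with
two balls removed, as in the statement.
\medskip

\noindent{\bf Step 3: strict positivity.} We use a conformal deformation in the manner of Aubin and Ehrlich \cite{Aub,Ehr}. Take a Morse function
\(f\) on \(P\) that equals \(r\) near each boundary component. After composing it with a diffeomorphism supported in the interior, we may assume
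that its finitely many critical points lie in \(\{\Ric>0\}\). Let \(Z\) be the compact set where \(\Ric\) is not positive definite. Put
\(u\coloneqq-\varepsilon e^{\lambda f}\) and \(\hat g\coloneqq e^{2u}g\). For fixed \(\lambda\), as \(\varepsilon\to0\) we have
\[
\Ric(\hat g)=\Ric(g)+\varepsilon e^{\lambda f}\Big[\lambda^2\big((n-2)\,\d f\otimes\d f+|\d f|^2g\big)
+\lambda\big((n-2)\nabla^2f+(\Delta f)g\big)\Big]+O(\varepsilon^2).
\]
Since \(\d f\neq0\) on \(Z\), we can fix \(\lambda\) so large that the bracket is uniformly positive definite on a neighbourhood of \(Z\). Outside that
neighbourhood, \(\Ric(g)\) is uniformly positive definite. So \(\Ric(\hat g)>0\) for small \(\varepsilon\). Near the boundary \(u\) depends only on
\(r\), so the collars are still warped products over \(\gS\). Their slopes tend to \(a'\) and \(b'\) as \(\varepsilon\to0\).
\end{proof}

We can now join the two manifolds.

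\begin{proof}[Proof of Theorem \ref{thm:glue}]
Let \(P\) be given by Proposition \ref{prop:pants} with \(a\coloneqq\min\{a_1,a_2\}\). On the outer collar we have \(\varphi''<0\) and \(b<\varphi'<1\).
So we can extend \(\varphi\) to a half-line, keeping these inequalities, in such a way that \(\varphi'(r)=b+e^{-r}\) for large \(r\). This attaches to
\(P\) an end with \(\Ric>0\). We call the resulting manifold \(P^+\).

Let \(\varphi_i\) be the warping function on the \(i\)-th inner collar. Translate the variable \(r\) so that \(\varphi_i(r_i)=a_ir_i\) at some interior
point \(r_i>0\) of the collar. Choose \(\delta<r_i\) such that \(J_i\coloneqq[r_i-\delta,r_i+\delta]\) lies in the interior of the collar. Since
\(\varphi_i'<a_i\), there is \(\kappa>0\) such that
\[
a_ir<\varphi_i(r)-2\kappa\ \text{ at }r=r_i-\delta,\qquad a_ir>\varphi_i(r)+2\kappa\ \text{ at }r=r_i+\delta.
\]
Let \(h_i\) be the warping function of the end of \(N_i\). The end of the rescaled manifold \((N_i,L^{-2}g)\) has warping function
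\(h_{i,L}(r)\coloneqq h_i(Lr)/L\), which converges smoothly to \(a_ir\) on compact subsets of \((0,\infty)\). On \(J_i\), define
\[
\psi_{i,L}\coloneqq{\rm min}_\kappa(h_{i,L},\varphi_i).
\]
For large \(L\), this function equals \(h_{i,L}\) near \(r_i-\delta\) and \(\varphi_i\) near \(r_i+\delta\). Both \(h_{i,L}\) and \(\varphi_i\) have negative
second derivative, and first derivative in \((0,1)\). By the properties of \({\rm min}_\kappa\), the same holds for \(\psi_{i,L}\). Hence
\(\d r^2+\psi_{i,L}^2\gS\) has \(\Ric>0\) on \(J_i\times\Sph\).

For \(i=1,2\), this annulus smoothly joins the disc \((N_i(L(r_i-\delta)),L^{-2}g)\) to \(P^+\) with the part \(\{r<r_i+\delta\}\) of its \(i\)-th collar
removed. We obtain a complete metric \(\tilde g_L\) on \(\R^n\) with \(\Ric>0\). Then \(M_L\coloneqq(\R^n,L^2\tilde g_L)\) is cone-ended of slope \(b\), and
i) holds for any \(c>0\) with \(3c<\min_i(r_i-\delta)\).

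Finally, the complement of the copies of \(N_1(cL/2)\) and \(N_2(cL/2)\) can be identified with a manifold that does not depend on \(L\). On it,
\(\tilde g_L\) is independent of \(L\) outside a compact set, and converges smoothly on that compact set as \(L\to\infty\). The end of \(P^+\) has bounded
geometry. So the curvature and the injectivity radius of \(\tilde g_L\) are uniformly controlled outside the copies of \(N_i(cL)\). Rescaling gives ii).
\end{proof}

\section{Proof of Theorems \ref{thm:none} and \ref{thm:all}}\label{s:all}
Fix \(\theta\in(0,1)\), and set \(a\coloneqq\theta^{1/(n-1)}\) and \(\mu\coloneqq1-a^2\). We define the model profile \(I_*\colon(0,\infty)\to(0,\infty)\) by
\begin{equation}\label{eq:model}
m_*(\rho)\coloneqq\frac{\mu\rho^2}{1+\rho^2},\qquad V_*\coloneqq V_{m_*},\qquad I_*(V_*(\rho))\coloneqq n\omega_n\rho^{n-1}.
\end{equation}
For \(v=V_*(\rho)\) we have \(I_*(v)/(c_nv^\beta)=(\omega_n\rho^n/V_*(\rho))^\beta\). Since \(m_*\to1-a^2\) at infinity, it follows that
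\begin{equation}\label{eq:large}
\lim_{v\to\infty}\frac{I_*(v)}{c_nv^\beta}=a^\beta=\theta^{1/n}.
\end{equation}
On each bounded interval, \(m_*\) is at least a positive multiple of \(\rho^2\). Hence for every \(\bar v>0\) there is \(\gamma>0\) such that
\begin{equation}\label{eq:small}
I_*(v)\leq(1-\gamma v^{2/n})\,c_nv^\beta\quad\text{ for every }v\in(0,\bar v].
\end{equation}

We need two auxiliary results. The first one provides the manifolds to be glued.

\begin{lemma}\label{lem:pieces}
Let \(A\subseteq(0,\infty)\) be compact, possibly empty, and let \(j\in\N\). There is a function \(m\) as in Proposition \ref{prop:radial} such that
\(N\coloneqq(\R^n,g_m)\) has slope greater than \(a\), has \(0<\Sec<1\), and satisfies:
\begin{itemize}
\item[\(\rm i)\)] \(I_N\geq I_*\), with equality exactly on \(A\).
\item[\(\rm ii)\)] \(I_N\leq I_*+1/j\) on \((0,j]\).
\end{itemize}
\end{lemma}
\begin{proof}
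The function \(K_*\coloneqq\mu/(1+\rho^2)\) satisfies
\[
K_*'=-\frac{2\mu\rho}{(1+\rho^2)^2},\qquad nK_*+\rho K_*'=\frac{(n-2)\mu}{1+\rho^2}+\frac{2\mu}{(1+\rho^2)^2}.
\]
So \(m_*\) satisfies \eqref{eq:cond}. In fact, on each bounded interval the three left-hand sides are at least a positive multiple of \(\rho^4\).

We first increase the slope. Fix a smooth \(\chi\colon[0,\infty)\to[0,1]\) that vanishes exactly on \([0,1]\) and equals \(1\) on \([2,\infty)\).
For \(R\geq1\), set
\[
m_R(\rho)\coloneqq\int_0^\rho\Big(1-\frac12\chi(s/R)\Big)m_*'(s)\,\d s.
\]
Then \(m_R'>0\) on \((0,\infty)\), \(m_R=m_*\) on \([0,R]\), and \(m_R<m_*\) on \((R,\infty)\). Also, \(m_R(L\rho)\) converges in \(C^\infty_{loc}(0,\infty)\)
to a positive constant smaller than \(\mu\) as \(L\to\infty\). For \(\rho\geq R\) we have
\[
m_R\geq\mu/2,\qquad\rho m_R'+\rho^2|m_R''|\leq C/R^2,
\]
with \(C\) independent of \(R\). As \(n\geq3\), \(m_R\) satisfies \eqref{eq:cond} when \(R\) is large. We fix such an \(R\), for which in addition
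\(A\cup(0,j]\subseteq(0,V_*(R))\).

Next we prescribe the contact set. Take a smooth function \(\psi\colon\R\to[0,\infty)\) whose zero set is
\((-\infty,0]\cup V_*^{-1}(A)\cup[2R,\infty)\). It vanishes to infinite order at \(0\). For small \(\varepsilon>0\), define \(m\) by
\[
V_m=V_{m_R}-\varepsilon\psi,\qquad\text{that is,}\qquad m\coloneqq1-\bigg(\frac{n\omega_n\rho^{n-1}}{V_{m_R}'-\varepsilon\psi'}\bigg)^2.
\]
The difference \(m-m_R\) is smooth, is supported in \([0,2R]\), and vanishes to infinite order at \(0\). Together with its first two derivatives, it is
bounded by \(C\varepsilon\rho^5\), with \(C\) independent of \(\varepsilon\). For \(m_R\), the left-hand sides in \eqref{eq:cond} are at least a positive
multiple of \(\rho^4\) on \((0,2R]\). Hence \(m\) satisfies \eqref{eq:cond} for small \(\varepsilon\). Moreover, \(m/\rho^2\) extends to a smooth even
function with value \(\mu<1\) at \(0\). So Proposition \ref{prop:radial} applies, the slope of \(N\) is greater than \(a\), and \(0<\Sec<1\).

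By construction \(V_m\leq V_*\), with equality at \(\rho>0\) exactly when \(V_*(\rho)\in A\). In view of \eqref{eq:profile} and \eqref{eq:model}, this
proves i). As \(\varepsilon\to0\), \(V_m\) converges to \(V_*\) uniformly on \([0,R]\), which gives ii).
\end{proof}

The second result says that gluing at a large scale preserves the lower bound \(I_*\) exactly, and creates no new cases of equality.

\begin{proposition}\label{prop:keep}
In Theorem \ref{thm:glue}, assume that \(b>a\), \(I_{N_1}\geq I_*\) and \(I_{N_2}\geq I_*\). Then \(I_{M_L}\geq I_*\) for all sufficiently large \(L\).
Moreover, for these \(L\), if \(I_{M_L}(v)=I_*(v)\), then \(I_{N_i}(v)=I_*(v)\) for some \(i\in\{1,2\}\).
\end{proposition}
\begin{proof}
We have \(\AVR(M_L)=b^{n-1}>\theta\) for every \(L\). By Theorem \ref{thm:known} i) and \eqref{eq:large}, there is \(\bar v\), independent of \(L\), such that
\(I_{M_L}>I_*\) on \([\bar v,\infty)\). Let \(\gamma\) be as in \eqref{eq:small} for this \(\bar v\). Take \(L\) so large that
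\begin{equation}\label{eq:L}
D\bar v^{1/n}<\min\{cL,L/C\},\qquad\frac{CD^2\bar v^{2/n}}{L^2}\leq1,\qquad\frac{C_nCD^2}{L^2}<\gamma,
\end{equation}
where \(c,C\) are the constants of Theorem \ref{thm:glue} and \(D=D(n,\theta)\).

Let \(v\leq\bar v\). By Theorem \ref{thm:known} iii) and Lemma \ref{lem:diam}, \(M_L\) has an isoperimetric set \(E\) of volume \(v\), and
\(E\Subset B\coloneqq B(x,Dv^{1/n})\) for some \(x\in M_L\). There are two cases.

Suppose that \(x\) belongs to the copy of \(N_i(2cL)\) for some \(i\). Then \(B\) is contained in the copy of \(N_i(3cL)\), by \eqref{eq:L}. So \(E\) can be
regarded as a subset of \(N_i\), and
\[
I_{M_L}(v)=\Per(E)\geq I_{N_i}(v)\geq I_*(v).
\]

Otherwise, \(B\) is disjoint from the copies of \(N_1(cL)\) and \(N_2(cL)\). Then Theorem \ref{thm:glue} ii), \eqref{eq:flat}, \eqref{eq:L} and
\eqref{eq:small} give
\[
I_{M_L}(v)=\Per(E)\geq\Big(1-\frac{C_nCD^2}{L^2}v^{2/n}\Big)c_nv^\beta>I_*(v).
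\]
Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
\ \\
{\bf i) \(\Rightarrow\) ii).} Write \(S=\bigcup_{j\geq1}S_j\) with \(S_j\) compact, possibly empty. Let \(N_j\) be given by Lemma \ref{lem:pieces} for
\(A=S_j\) and the integer \(j\). Let \(Q_j\subseteq N_j\) be the closed centred ball of volume \(\max(S_j\cup\{j\})\), and let \(o\) be the centre of \(N_1\).

We construct by induction cone-ended manifolds \(M_j\) of slopes \(b_j>a\), open discs \(\Omega_j=M_j(t_j)\) and radii \(\rho_j\geq j\) such that:
\begin{itemize}
\item[a)] \(|\Sec|\leq1\) on \(M_j\), and \(b_j<a+1/j\).
\item[b)] \(I_{M_j}\geq I_*\), and equality can hold only on \(S_1\cup\dots\cup S_j\).
\item[c)] \(\Omega_j\) contains an isometric copy of a neighbourhood of \(Q_j\). If \(j\geq2\), it also contains an isometric copy of a neighbourhood of
\(\overline\Omega_{j-1}\), which we use to regard \(\overline\Omega_{j-1}\), and thus \(o\), as lying in \(\Omega_j\).
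\item[d)] The closed ball of \(M_j\) with centre \(o\) and radius \(\rho_j\) lies in \(\Omega_j\), and
\[
\bigg|\frac{|B(o,\rho_j)|}{\omega_n\rho_j^n}-b_j^{n-1}\bigg|<\frac1j.
\]
\end{itemize}
Start with \(M_1\coloneqq N_1\). Given \(M_j\) and \(\Omega_j\), choose \(b_{j+1}>a\) smaller than \(b_j\), than the slope of \(N_{j+1}\) and than
\(a+1/(j+1)\). Apply Theorem \ref{thm:glue} to \(M_j\) and \(N_{j+1}\) with \(b=b_{j+1}\). Take \(L\) so large that Proposition \ref{prop:keep} applies, that
\(C/L^2\leq1\), and that
\[
\overline\Omega_j\subseteq M_j(3cL),\qquad Q_{j+1}\subseteq N_{j+1}(3cL).
\]
Let \(M_{j+1}\) be the resulting manifold. It satisfies a) and b). At each stage, including the first, c) and d) are obtained by choosing first the radius and
then the disc large enough.

Let \(M\) be the increasing union of the discs \(\Omega_j\), with the metric they carry. Each closed disc lies in the interior of the next one, so \(M\) is
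diffeomorphic to \(\R^n\) by the disc theorem \cite{Pal}. Clearly \(\Ric>0\) and \(|\Sec|\leq1\) on \(M\). By d), the closed ball of radius \(\rho_j\) about \(o\)
is the same in \(M\) and in \(M_j\), and is thus compact. Hence \(M\) is complete, and
\[
\AVR(M)=\lim_{j\to\infty}b_j^{n-1}=\theta.
\]

We now compute \(I_M\). A bounded set \(E\subseteq M\) of volume \(v>0\) is compactly contained in some \(\Omega_j\). So b) gives
\begin{equation}\label{eq:bounded}
\Per(E)\geq I_*(v),\quad\text{ with strict inequality if }v\notin S.
\end{equation}
If \(E\) is any set of finite perimeter and volume \(v\), then the coarea formula gives radii \(r_k\to\infty\) with
\(\limsup_k\Per(E\cap B(o,r_k))\leq\Per(E)\). As \(I_*\) is continuous, \eqref{eq:bounded} yields \(I_M\geq I_*\).

Conversely, for \(j\geq v\) the centred ball of \(N_j\) of volume \(v\) lies in \(Q_j\), and so has a copy in \(M\). By \eqref{eq:profile} and
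Lemma \ref{lem:pieces} ii), its perimeter is at most \(I_*(v)+1/j\). Therefore \(I_M=I_*\).

If \(v\in S_j\), then the centred ball of \(N_j\) of volume \(v\) lies in \(Q_j\) and has perimeter \(I_*(v)\), by Lemma \ref{lem:pieces} i). Its copy in \(M\)
is isoperimetric, so \(S\subseteq\Ex(M)\). On the other hand, every isoperimetric set of \(M\) is bounded, by Lemma \ref{lem:diam}. Hence \eqref{eq:bounded}
gives \(\Ex(M)\subseteq S\). This proves ii), together with the last sentence of the statement.
\medskip

\noindent{\bf ii) \(\Rightarrow\) iii).} By the Bishop--Gromov inequality, \(|B(x,1)|\geq\theta\omega_n\) for every \(x\in M\).
\medskip

\noindent{\bf iii) \(\Rightarrow\) i).} The manifold \(M\) has infinite volume, and it is a non-branching \({\sf MCP}(K,n)\) space for some \(K\in\R\).
By \cite[Theorem 1.3 vi)]{PR}, isoperimetric sets in an essentially non-branching \({\sf MCP}(K,N)\) space with \(\inf_x|B(x,1)|>0\) are bounded; in the
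present setting this also follows from \cite{APP}. Fix \(o\in M\). Then \(\Ex(M)=\bigcup_kS_k\), where \(S_k\) is the set of those \(v\in[1/k,k]\) for which
some isoperimetric set of volume \(v\) lies in the closed ball \(\bar B(o,k)\). It remains to show that \(S_k\) is closed.

The profile \(I_M\) is upper semicontinuous. Indeed, given a set \(F\) of volume \(v\), we can reach every nearby volume by removing a small ball centred at
a density point of \(F\), or by adding one centred at a density point of \(M\setminus F\). The perimeter increases by at most the perimeter of that ball.

Now let \(v_i\in S_k\) converge to \(v\), and let \(E_i\subseteq\bar B(o,k)\) be isoperimetric sets of volume \(v_i\). Their perimeters are bounded, so a
subsequence converges in \(L^1\) to a set \(E\subseteq\bar B(o,k)\) of volume \(v\). We have
\[
\Per(E)\leq\limsup_{i\to\infty}I_M(v_i)\leq I_M(v).
\]
Hence \(v\in S_k\).
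\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:none}]
Apply Theorem \ref{thm:all} with \(S=\varnothing\).
\end{proof}

\end{document}
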